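\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}

\title[The Levi determinant flow]{The Levi determinant flow and the K\"ahler-Einstein volume form of pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a sharp logarithmic factor, the size of the K\"ahler-Einstein volume form of an arbitrary bounded pseudoconvex domain in $\C^n$. It is governed by the time $v(z)$ that the boundary needs to reach the point $z$, when it moves inward by the $(n+1)$-th root of its Levi determinant.

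We prove that this flow has a unique weak solution and that $-\log v$ is plurisubharmonic. We show that the logarithmic factor can be dropped exactly when the K\"ahler-Einstein potential has bounded gradient, and we give a domain with real analytic boundary whose K\"ahler-Einstein metric is not K\"ahler hyperbolic.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section*{Introduction}

By the work of Cheng-Yau \cite{CY80} and Mok-Yau \cite{MY83}, every bounded pseudoconvex domain $\Omega\subset\C^n$ carries a unique complete K\"ahler metric $\omega$ with ${\rm Ric}(\omega)=-\omega$. One has $\omega=dd^cu$, where
$$
\det\left(\frac{\partial^2u}{\partial z_j\partial\bar z_k}\right)=e^u .
$$
When $\Omega$ is smooth and strongly pseudoconvex, the growth of the volume density $e^u$ can be read off the boundary \cite{Fef76,CY80}. If $\delta$ is the distance to $\partial\Omega$ and $\K$ is the determinant of the Levi form, then
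\begin{equation}\tag{$*$}\label{eq: CY}
e^u\sim (n+1)^n\,\frac{\K}{(2\delta)^{n+1}} .
\end{equation}

This formula gives no estimate at points where $\K$ vanishes or is undefined. Sharp substitutes are known in situations where the domain can be rescaled to a controlled model, such as Thullen domains \cite{Bla86}, convex domains \cite{Fra91}, domains with the uniform squeezing property \cite{Yeu09}, and neighborhoods of strictly pseudoconvex points \cite{Gon18}. For a general domain, the best bounds that we know of are those of Mok and Yau,
$$
c\,\delta^{-2}(\log\delta)^{-2}\le e^u\le C\,\delta^{-2n}\quad\text{near }\partial\Omega ,
$$
and they differ by a power of $\delta$ as soon as $n\ge2$.

\smallskip

In one variable much more is known. Beardon and Pommerenke \cite{BP78} have shown that the Poincar\'e density of any bounded domain is comparable to $\delta^{-2}$ up to a logarithmic factor, with absolute constants. Osgood \cite{Osg82} has shown that this factor is absent precisely when $u$ has bounded gradient for the Poincar\'e metric.

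In this article we extend both results to all dimensions, with no assumption on the boundary. The euclidean distance must be replaced by a function which also sees the complex tangential directions, and we obtain this function from a curvature flow.

\smallskip

Let the boundary of $\Omega$ move inward with normal speed $\frac12\K^{1/(n+1)}$, and let $v(z)$ be the time at which it reaches $z$. As long as the motion is smooth, $v$ solves
\begin{equation}\tag{LDF}\label{eq: LDF}
L(-v)=1\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega,
\end{equation}
where
$$
L(w):=-\det\begin{pmatrix}0&w_{\bar k}\\ w_j&w_{j\bar k}\end{pmatrix}.
$$
Moreover $v\sim2\delta\,\K^{-1/(n+1)}$ near $\partial\Omega$, so that \eqref{eq: CY} reads $e^u\sim(n+1)^nv^{-(n+1)}$. In this form the formula no longer refers to the regularity of the boundary.

The speed of the flow is, up to a constant, the density of Fefferman's invariant hypersurface measure \cite{Fef79,Bar06,BH11}. We therefore call $v$ the \emph{Fefferman distance}. It equals $2\delta$ when $n=1$, and on tube domains the motion is the affine normal flow \cite{And96}. The flow by the \emph{trace} of the Levi form has been studied by Slodkowski-Tomassini \cite{ST97} and Huisken-Klingenberg \cite{HK99}.

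We introduce weak solutions of \eqref{eq: LDF} in Section \ref{sec: weak} and construct them in Section \ref{sec: construction}, where we also prove that they satisfy Oka's lemma:

\begin{thmA}
Let $\Omega\Subset\C^n$ be a pseudoconvex domain. Then \eqref{eq: LDF} has a unique viscosity solution $v\in\mathcal C^0(\bar\Omega)$. This function is positive in $\Omega$ and H\"older continuous of exponent $2/(n+1)$ on $\bar\Omega$, and
$$
-\log v\ \text{ is plurisubharmonic in }\Omega .
$$
In particular the open sets $\{v>t\}$ are pseudoconvex for all $t>0$.
\end{thmA}

This is proved in Theorem \ref{thm: existence}. We use the elliptic regularization of Evans and Spruck \cite{ES91}, which turns out here to be a complex Monge-Amp\`ere equation. The plurisubharmonicity of $-\log v$ comes from a differential Harnack inequality, in the spirit of Chow's inequality for the Gauss curvature flow \cite{Cho91}.

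\smallskip

Let $T:=\max_\Omega v$ denote the extinction time of the flow. Our main result is the following:

\begin{thmB}
There are constants $c_n,C_n>0$, depending only on $n$, such that on every pseudoconvex domain $\Omega\Subset\C^n$,
$$
\frac{c_n}{v^{n+1}\,\bigl(1+\log(T/v)\bigr)^2}\ \le\ e^u\ \le\ \frac{C_n}{v^{n+1}} .
$$
\end{thmB}

Thus $u=-(n+1)\log v+O(\log\log(1/\delta))$ near any pseudoconvex boundary. Theorem B is the combination of Theorem \ref{thm: lower} and Theorem \ref{thm: upper}.

The upper bound is the harder one. In dimension one it follows by inscribing a disc, an argument which has no counterpart here, and the maximum principle breaks down at the critical points of $u$. We rely instead on energy estimates for mixed Monge-Amp\`ere measures, of the kind introduced by Bedford and Taylor \cite{BT82}, and on De Giorgi's iteration. These require a lower bound on the Ricci curvature of $\omega$, but no control of its sectional curvature or injectivity radius.

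We next characterize the domains for which no logarithm is needed:

\begin{thmC}
Let $\Omega\Subset\C^n$ be a pseudoconvex domain. The following are equivalent:
\begin{enumerate}
\item $e^u\ge c\,v^{-(n+1)}$ in $\Omega$ for some $c>0$;
\item $|\partial u|^2_\omega\le\Gamma$ in $\Omega$ for some $\Gamma>0$.
\end{enumerate}
Each of the constants $c,\Gamma$ can be chosen in terms of the other one and of $n$.
\end{thmC}

The proof is given in Section \ref{sec: gradient}. Condition (2) implies that $\omega$ is \emph{K\"ahler hyperbolic} in the sense of Gromov \cite{Gro91}, i.e.\ is the differential of a bounded $1$-form. It holds on smooth strongly pseudoconvex domains and on bounded symmetric domains (see \cite{CL20,CLS25,CL26}). The corresponding property of the Bergman metric on weakly pseudoconvex domains has been investigated by Donnelly \cite{Don97}. To our knowledge it was not known whether $\omega$ is K\"ahler hyperbolic on every smoothly bounded pseudoconvex domain. As an application of Theorem B we show that it is not:

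\begin{thmD}
Consider the pseudoconvex domain with real analytic boundary
$$
\Omega=\{z\in\C^3\ ;\ |z_1|^2+|z_2|^4|z_3|^2+|z_2|^8+|z_3|^8<1\}.
$$
\begin{enumerate}
\item The lower bound of Theorem B is attained, up to a constant factor, along a sequence of points tending to $\partial\Omega$.
\item The metric $\omega$ is not K\"ahler hyperbolic.
\item The metric $\omega$ is not dominated by any multiple of the Kobayashi-Royden metric.
\end{enumerate}
\end{thmD}

This is established in Section \ref{sec: example}. The domain is modelled on Herbort's example of logarithmic growth for the Bergman kernel \cite{Her83}. We refer to \cite{WY20} for an account of comparison results between invariant metrics.

Let us stress that Theorem B reduces the growth of $e^u$ to a local evolution of the boundary, which can be estimated by barriers as in Section \ref{sec: example}. It is not a closed formula in terms of a defining function. We do not address the smoothness of the flow.

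\bigskip
\centerline{{\it Notations and conventions}}
\medskip

Throughout the article $n\ge2$ and $\Omega\Subset\C^n$ is a pseudoconvex domain.

\subsubsection*{Operators}
We normalize $d^c$ so that $dd^c=i\partial\bar\partial$. We write $Hw=(w_{j\bar k})$ for the complex Hessian of $w$, and $J_F$ for the complex Jacobian of a holomorphic map $F$. For a K\"ahler metric $g$ we set $\Delta_g=g^{j\bar k}\partial_j\partial_{\bar k}$ and $|\partial w|_g^2=g^{j\bar k}w_jw_{\bar k}$. The Levi determinant of a hypersurface $\{\rho=0\}$ is $\K=L(\rho)/|\partial\rho|^{n+1}$.

\subsubsection*{The exhaustion}
We fix an increasing sequence of smooth strongly pseudoconvex domains $\Omega_j\Subset\Omega$ whose union is $\Omega$. Each of them has a defining function which is strictly plurisubharmonic (psh) near $\bar\Omega_j$.

\subsubsection*{The K\"ahler-Einstein potential}
We use the following facts from \cite{CY80,MY83}.
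\begin{itemize}
\item The potential $u_j$ of $\Omega_j$ is smooth, tends to $+\infty$ at $\partial\Omega_j$, and decreases to $u$ as $j\to+\infty$.
\item If $\Omega'$ is a bounded pseudoconvex domain with potential $u'$ and $F:\Omega'\to\Omega$ is holomorphic, then
\begin{equation}\tag{S}\label{eq: Schwarz}
|J_F|^2\,e^{u\circ F}\le e^{u'} .
\end{equation}
\end{itemize}

\section{Weak solutions}\label{sec: weak}

In this section we give a meaning to \eqref{eq: LDF} for continuous functions, and we prove uniqueness and a priori bounds.

\subsection{The Levi operator}

Let $Q$ be a hermitian matrix and $p\in\C^n$. We write $p\otimes\bar p=(p_j\bar p_k)$ and $p^\perp=\{\xi\ ;\ \sum p_j\xi_j=0\}$. Since $p\otimes\bar p$ has rank at most one, there is a number $L(p,Q)$ such that
\begin{equation}\label{eq: det}
\det(Q+s\,p\otimes\bar p)=\det Q+s\,L(p,Q),\qquad s\in\R .
\end{equation}
One has $L(0,Q)=0$, and $L(p,Q)=|p|^2\det(Q|_{p^\perp})$ if $p\neq0$. If $Q>0$, then
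\begin{equation}\label{eq: L norm}
L(p,Q)=|p|_Q^2\,\det Q .
\end{equation}
The operator of the introduction is $L(w)=L(\partial w,Hw)$. Equivalently,
\begin{equation}\label{eq: L form}
n\,dw\wedge d^cw\wedge(dd^cw)^{n-1}=L(w)\,(dd^c|z|^2)^n .
\end{equation}

We set $L^+(p,Q):=L(p,Q)$ if $Q|_{p^\perp}\ge0$, and $L^+(p,Q):=0$ otherwise. This function is continuous, and it is nondecreasing in $Q$. If $\chi'>0$ and $F$ is locally biholomorphic, then
\begin{equation}\label{eq: covariance}
L(\chi\circ w)=\chi'(w)^{n+1}L(w),\qquad L(w\circ F)=|J_F|^2\,L(w)\circ F,
\end{equation}
and the same rules hold for $L^+$.

\begin{defi}
A continuous function $w$ is a \emph{subsolution} if $L^+(\f)(z)\ge1$ whenever a $\mathcal C^2$ function $\f$ touches $w$ from above at $z$. It is a \emph{supersolution} if $L^+(\f)(z)\le1$ whenever $\f$ touches $w$ from below at $z$.

We say that $v\in\mathcal C^0(\bar\Omega)$ is a \emph{solution of \eqref{eq: LDF}} if $v=0$ on $\partial\Omega$ and $-v$ is both a subsolution and a supersolution in $\Omega$.
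\end{defi}

\begin{pro}\label{pro: comparison}
Let $D\Subset\C^n$ be open, and let $w_1,w_2\in\mathcal C^0(\bar D)$ be a subsolution and a supersolution. If $w_1\le w_2$ on $\partial D$, then $w_1\le w_2$ in $D$.
\end{pro}

\begin{proof}
Fix $\lambda>1$ and assume that the maximum of $\lambda w_1-w_2$ is not attained on $\partial D$. Then for large $\alpha$ the function $\lambda w_1(x)-w_2(y)-\alpha|x-y|^2$ has its maximum in $D\times D$. By \cite[Theorem 3.2]{CIL92} there are a limiting superjet of $\lambda w_1$ and a limiting subjet of $w_2$ with the same gradient $p$, whose complex Hessians satisfy $Q_1\le Q_2$. Since $L^+$ is continuous and monotone, \eqref{eq: covariance} gives
$$
\lambda^{n+1}\le L^+(p,Q_1)\le L^+(p,Q_2)\le1,
$$
which is absurd. It remains to let $\lambda\to1$.
\end{proof}

Thus \eqref{eq: LDF} has at most one solution. This solution is nonnegative, since constants are supersolutions, and it increases with the domain.

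\subsection{Barriers}

\begin{pro}\label{pro: barriers}
Assume that $\Omega\subset\{|z|<R\}$ and that $v$ solves \eqref{eq: LDF}. Set $M:=(n+1)\bigl(8(2R^2)^{n-1}\bigr)^{1/(n+1)}$. Then
\begin{equation}\label{eq: barriers}
\delta^{\frac{2n}{n+1}}\le v\le M\,\delta^{\frac2{n+1}} .
\end{equation}
If $v$ is extended by zero, then $|v(z+h)-v(z)|\le M|h|^{\frac2{n+1}}$ for all $z,h\in\C^n$.
\end{pro}

\begin{proof}
The function $\frac{n+1}{n}\bigl(|z-a|^{\frac{2n}{n+1}}-r^{\frac{2n}{n+1}}\bigr)$ satisfies $L^+=1$ away from $a$, and it is $\mathcal C^1$ with a critical point at $a$. It is therefore a supersolution. Comparing it with $-v$ on the ball of center $a\in\Omega$ and radius $r=\delta(a)$ gives the lower bound.

Set $\theta:=-2\log\delta+|z|^2/(2R^2)$ and let $\f$ touch $\theta$ from above at $z$. Since $-\log\delta$ is psh, $H\f(z)\ge I/(2R^2)$. If $b\in\partial\Omega$ is closest to $z$, then $\f-|\cdot|^2/(2R^2)$ touches $-2\log|\cdot-b|$ from above at $z$, so these two functions have the same gradient there. Hence $|\partial\f(z)|\ge\frac1\delta-\frac1{2R}\ge\frac1{2\delta}$, and
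$$
L^+(\f)(z)\ge\frac{(2R^2)^{1-n}}{4\delta(z)^2}\ge\frac{(2R^2)^{1-n}}8\,e^{\theta(z)} .
$$
By \eqref{eq: covariance}, $-Me^{-\theta/(n+1)}$ is a subsolution. It vanishes on $\partial\Omega$, and the upper bound follows.

For the last statement we use Walsh's translation argument \cite{Wal69}. By \eqref{eq: barriers} the inequality holds when $z\notin D:=\Omega\cap(\Omega-h)$. It extends to $D$ by Proposition \ref{pro: comparison}, because the equation is invariant under translations and under the addition of constants.
\end{proof}

\section{Construction of the Fefferman distance}\label{sec: construction}

In the first two subsections we assume that $\Omega=\{\rho<0\}$ is smooth and strongly pseudoconvex, with $\rho$ strictly psh near $\bar\Omega$.

\subsection{Elliptic regularization}

For $\Lambda\ge1$ we consider the Dirichlet problem
\begin{equation}\label{eq: reg}
\det(Hw+\Lambda\,\partial w\otimes\bar\partial w)=\Lambda\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega ,
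\end{equation}
where the matrix is required to be positive definite. By \eqref{eq: det} the equation reads $L(w)+\Lambda^{-1}\det Hw=1$. In terms of the strictly psh function $\phi=e^{\Lambda w}$ it becomes
\begin{equation}\label{eq: reg phi}
\det H\phi=\Lambda^{n+1}\phi^n .
\end{equation}

\begin{lem}\label{lem: reg}
Problem \eqref{eq: reg} has a solution $w_\Lambda\in\mathcal C^\infty(\bar\Omega)$, which is negative in $\Omega$. The quantities $\max_{\bar\Omega}|\partial w_\Lambda|$ and $\max_{\partial\Omega}L(w_\Lambda)$ are bounded independently of $\Lambda$.
\end{lem}

\begin{proof}
Fix $a$ with ${\rm dist}(a,\Omega)\ge1$, and set $N:=\max_{\bar\Omega}|z-a|^2$ and $\underline w:=|z-a|^2-N$. Then $L(\underline w)\ge1$ and $H\underline w>0$. Hence $\underline\phi:=e^{\Lambda\underline w}$ is strictly psh and satisfies $\det H\underline\phi>\Lambda^{n+1}\underline\phi^n$.

Let $G:\R\to\,]0,+\infty[$ be a smooth nondecreasing function with $G(s)=\Lambda^{n+1}s^n$ for $s\ge e^{-\Lambda N}$. By \cite[Theorem 1.1]{CKNS85} there is a strictly psh $\phi\in\mathcal C^\infty(\bar\Omega)$ with $\det H\phi=G(\phi)$ and $\phi=1$ on $\partial\Omega$. At a negative minimum of $\phi-\underline\phi$ we would have $G(\phi)\ge\det H\underline\phi>G(\underline\phi)\ge G(\phi)$. Thus $e^{-\Lambda N}\le\underline\phi\le\phi<1$ in $\Omega$. It follows that $w_\Lambda:=\Lambda^{-1}\log\phi$ solves \eqref{eq: reg}, with $-N\le w_\Lambda<0$.

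Choose $\e,\lambda>0$, independent of $\Lambda$, such that $L(\lambda\rho)\ge1$ on the collar $\{-\e\le\rho\le0\}$ and $\lambda\e\ge N$. The function $\lambda\rho-w_\Lambda$ is nonpositive on the boundary of the collar. At an interior maximum we would get $\Lambda\ge\det(\lambda H\rho)+\Lambda L(\lambda\rho)>\Lambda$. Hence $\lambda\rho\le w_\Lambda\le0$ on the collar.

On $\partial\Omega$ we thus have $\partial w_\Lambda=\mu\,\partial\rho$ with $0\le\mu\le\lambda$, and $L(w_\Lambda)=\mu^{n+1}L(\rho)$. Finally, the first order derivatives of $w_\Lambda$ solve a linear elliptic equation without term of order zero, so their extrema are attained on $\partial\Omega$.
\end{proof}

\begin{lem}\label{lem: convergence}
As $\Lambda\to+\infty$, the functions $v_\Lambda:=-w_\Lambda$ converge uniformly on $\bar\Omega$ to a solution of \eqref{eq: LDF}.
\end{lem}

\begin{proof}
By Lemma \ref{lem: reg} and uniqueness, it suffices to show that any uniform cluster point $w$ of $(w_\Lambda)$ is a subsolution and a supersolution.

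Assume that $w-\f$ has a strict local maximum at $z$. Along a subsequence, $w_\Lambda-\f$ has local maxima at points $z_\Lambda\to z$. At these points $H\f+\Lambda\,\partial\f\otimes\bar\partial\f$ is positive definite, with determinant at least $\Lambda$. Hence
$$
L^+(\f)=L(\f)\ge1-\Lambda^{-1}\det H\f\quad\text{at }z_\Lambda,
$$
and $L^+(\f)(z)\ge1$.

Assume now that $w-\f$ has a strict local minimum at $z$ and that $L^+(\f)(z)>1$. Then $\partial\f(z)\ne0$ and $H\f(z)$ is positive definite on $\partial\f(z)^\perp$. Therefore $H\f+\Lambda\,\partial\f\otimes\bar\partial\f>0$ in a fixed neighborhood of $z$ for all large $\Lambda$. At local minima $z_\Lambda\to z$ of $w_\Lambda-\f$ we obtain $\det H\f+\Lambda L(\f)\le\Lambda$, a contradiction for large $\Lambda$.
\end{proof}

\subsection{A Harnack inequality}

Recall Bochner's formula for the potential $\phi$ of a K\"ahler metric $g=H\phi$. If $P:=|\partial\phi|_g^2$ and $\phi^k:=g^{k\bar l}\phi_{\bar l}$, then $\Delta_g\phi=n$ and
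\begin{equation}\label{eq: Bochner}
P_j=\phi_{;jk}\,\phi^k+\phi_j,\qquad
\Delta_gP=|\phi_{;jk}|_g^2+n+R_{j\bar k}\,\phi^j\overline{\phi^k}.
\end{equation}
Here $\phi_{;jk}$ is the covariant Hessian of type $(2,0)$, and $R_{j\bar k}=-(\log\det g)_{j\bar k}$.

We apply this to $\phi=e^{\Lambda w_\Lambda}$. Set
$$
\tau:=\log\phi=\Lambda w_\Lambda,\qquad q:=P/\phi .
$$
By \eqref{eq: L norm}, \eqref{eq: covariance} and \eqref{eq: reg phi}, we have $q=L(w_\Lambda)$. Moreover $R_{j\bar k}=-n\tau_{j\bar k}$, hence
\begin{equation}\label{eq: Ricci}
R_{j\bar k}\,\phi^j\overline{\phi^k}=nq(q-1).
\end{equation}

\begin{lem}\label{lem: Harnack}
Fix $\tau_1\le0$ and $s_0\ge1$, and set $s:=s_0+\tau_1-\tau$. If $s_0(q-1)\le b$ on $\{\tau=\tau_1\}$, then
$$
(q-1)\,s\le\max\left(b,\,1+\frac1{s_0}\right)\quad\text{on }\{\tau\le\tau_1\}.
$$
\end{lem}

\begin{proof}
Let $m$ be the maximum of $(q-1)s$ on the compact set $\{\tau\le\tau_1\}\subset\bar\Omega$. We can assume that $m>1$ and that $m$ is attained at a point $z$ where $\tau<\tau_1$, so that $z\in\Omega$.

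Set $Q(\tau):=1+m/s$ and $\chi(\phi):=\phi\,Q(\log\phi)$. Then $P-\chi(\phi)$ has a local maximum at $z$, equal to zero. At this point $P>0$ and $\phi_{;jk}\phi^k=(\chi'-1)\phi_j$, so $|\phi_{;jk}|^2_g\ge(\chi'-1)^2$. Since $\Delta_g\chi(\phi)=n\chi'+\chi''P$, formulas \eqref{eq: Bochner} and \eqref{eq: Ricci} yield
$$
0\ge(\chi'-1)^2+n+nQ(Q-1)-n\chi'-\chi\chi'' .
$$
Denote by a dot the derivative in $\tau$. We have $\chi'=Q+\dot Q$ and $\chi\chi''=Q(\dot Q+\ddot Q)$, with $\dot Q=m/s^2$ and $\ddot Q=2m/s^3$. The inequality becomes
\begin{align*}
0&\ge(n+1)(Q-1)^2+(Q-n-2)\dot Q+\dot Q^2-Q\ddot Q\\
&=\frac m{s^2}\left((n+1)(m-1)+(m-1)\Bigl(\frac1s-\frac1{s^2}\Bigr)-\frac1s-\frac1{s^2}\right).
\end{align*}
As $s\ge s_0\ge1$, we get $(n+1)(m-1)\le2/s_0$.
\end{proof}

\begin{pro}\label{pro: Harnack}
Fix an open set $U\Subset\Omega$ and $\e>0$. For $\Lambda$ large enough, $v_\Lambda^{-\e}$ is psh in $U$ and $L(-v_\Lambda)\le1+\e$ in $U$.
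\end{pro}

\begin{proof}
By Lemma \ref{lem: reg} there is $b\ge2$, independent of $\Lambda$, such that $q\le b$ on $\partial\Omega=\{\tau=0\}$. Lemma \ref{lem: Harnack} with $\tau_1=0$ and $s_0=1$ gives $(q-1)(1-\tau)\le b$ in $\Omega$.

We apply the lemma again with $s_0=\sqrt\Lambda$ and $\tau_1=-b\sqrt\Lambda$. The previous estimate shows that $s_0(q-1)\le1$ on $\{\tau=\tau_1\}$. Therefore
$$
\Lambda(q-1)\le\frac{1+\Lambda^{-1/2}}{v_\Lambda-b\Lambda^{-1/2}}\quad\text{wherever }v_\Lambda>b\Lambda^{-1/2}.
$$
By Lemma \ref{lem: convergence} and \eqref{eq: barriers}, $v_\Lambda$ is bounded below on $U$ by a positive constant for large $\Lambda$. Increasing $\Lambda$, we thus have on $U$
\begin{equation}\label{eq: Harnack}
\Lambda(q-1)\le\gamma:=\frac{1+\e}{v_\Lambda}\qquad\text{and}\qquad q\le1+\e .
\end{equation}

Set $p=\partial w_\Lambda$. The Hessian of $v_\Lambda^{-\e}$ is a positive multiple of $Hw_\Lambda+\gamma\,p\otimes\bar p$. This matrix is a rank one perturbation of the positive definite matrix $Hw_\Lambda+\Lambda\,p\otimes\bar p$, so it is semi-positive as soon as its determinant is nonnegative. By \eqref{eq: det} this determinant equals $\gamma q-\Lambda(q-1)$. It is nonnegative if $q\le1$ because $q\ge0$, and if $q>1$ by \eqref{eq: Harnack}.
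\end{proof}

\subsection{The general case}

We now let $\Omega$ be any bounded pseudoconvex domain. It will be convenient to work with
$$
\psi:=(n+1)\log\frac{n+1}{v}.
$$
By \eqref{eq: covariance}, \eqref{eq: LDF} is equivalent to the equation $L^+(\psi)=e^\psi$ in the viscosity sense, with $\psi\to+\infty$ at $\partial\Omega$.

\begin{theorem}\label{thm: existence}
Problem \eqref{eq: LDF} has a unique solution $v$. It satisfies the estimates of Proposition \ref{pro: barriers}, and $\psi$ is psh.

Moreover, given an open set $U\Subset\Omega$ and $\eta>0$, there is a smooth psh function $\tilde\psi$ near $\bar U$ such that
\begin{equation}\label{eq: approx}
|\tilde\psi-\psi|\le\eta\qquad\text{and}\qquad L(\tilde\psi)\le2e^{\tilde\psi}.
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $\Omega$ is smooth and strongly pseudoconvex. Existence is Lemma \ref{lem: convergence}. Set
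$$
\tilde\psi:=(n+1)\left(\log(n+1)+\frac{v_\Lambda^{-\e}-1}{\e}\right),
$$
so that $L(\tilde\psi)=\bigl((n+1)v_\Lambda^{-1-\e}\bigr)^{n+1}L(-v_\Lambda)$. Take $\e$ small and then $\Lambda$ large. By Proposition \ref{pro: Harnack}, $\tilde\psi$ is psh near $\bar U$ and satisfies \eqref{eq: approx}.

In general, let $v_j$ be the solution on $\Omega_j$, extended by zero. The sequence $(v_j)$ is increasing, and it is equicontinuous on $\C^n$ by Proposition \ref{pro: barriers}. It therefore converges uniformly to a function $v$ which vanishes outside $\Omega$. Since $L^+$ is continuous, viscosity solutions are stable under uniform limits, so $v$ solves \eqref{eq: LDF}. The associated functions $\psi_j$ converge locally uniformly to $\psi$, which gives \eqref{eq: approx} on $\Omega$. In particular $\psi$ is psh, being a locally uniform limit of psh functions.
\end{proof}

This proves Theorem A. Note that the level sets of $v$ have empty interior, as constants are not subsolutions. Note also that if $F:\Omega\to\Omega'$ is a biholomorphism with constant Jacobian, then $v_{\Omega'}\circ F=|J_F|^{2/(n+1)}v_\Omega$ by \eqref{eq: covariance} and uniqueness.

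\section{The K\"ahler-Einstein volume form}\label{sec: volume}

We now compare $u$ with $\psi$. In this section the letter $C$ stands for positive constants depending only on $n$.

\subsection{The lower bound}

\begin{theorem}\label{thm: lower}
Set $\psi_0:=\min_\Omega\psi$. Then
$$
e^u\ge2^{2-n}\,\frac{e^\psi}{(4+\psi-\psi_0)^2}\quad\text{in }\Omega .
$$
\end{theorem}

Since $\psi-\psi_0=(n+1)\log(T/v)$, this is the lower bound of Theorem B.

\begin{proof}
Set $\chi(t):=t-2\log(4+t-\psi_0)$. For $t\ge\psi_0$ we have $\chi'\ge1/2$ and $\chi''e^t=2e^{\chi}$. The function $\chi(\psi)-u_j$ attains its maximum $c$ at some point $z\in\Omega_j$, and $\f:=\chi^{-1}(u_j+c)$ touches $\psi$ from above at $z$. Hence $L(\f)\ge e^\psi$ at $z$. Moreover $H\f(z)\ge0$, because $\psi$ is psh. Using \eqref{eq: det} we obtain at $z$
$$
e^{u_j}=\det\bigl(\chi'H\f+\chi''\,\partial\f\otimes\bar\partial\f\bigr)\ge(\chi')^{n-1}\chi''L(\f)\ge2^{2-n}e^{\chi(\psi)} .
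$$
Thus $e^c\le2^{n-2}$, and the result follows as $j\to+\infty$.
\end{proof}

\subsection{Riemannian tools}

Let $d$ be the distance of $\omega$, let $B(x,r)$ denote its balls, and set $V(x):=\int_{B(x,1)}\omega^n$. The metric $\omega$ is complete and its Ricci curvature is bounded below, so the following facts hold.

\smallskip
\noindent{\it Volume growth.} By the Bishop-Gromov theorem there is $A_0=A_0(n)$ such that
\begin{equation}\label{eq: BG}
\int_{B(x,r)}\omega^n\le e^{A_0r}\,V(x),\qquad r\ge1 .
\end{equation}

\noindent{\it Sobolev inequality.} Set $\kappa:=n/(n-1)$. By \cite[Theorem 3.1]{SC92}, every locally Lipschitz function $h$ satisfies
\begin{equation}\label{eq: Sobolev}
\left(\frac1{V(x)}\int_{B(x,1)}|h|^{2\kappa}\omega^n\right)^{1/\kappa}\le\frac C{V(x)}\int_{B(x,2)}\bigl(|\partial h|_\omega^2+h^2\bigr)\omega^n .
\end{equation}

\noindent{\it Mean value inequality.} If $P\ge0$ is smooth and $\Delta_\omega P\ge-P$, then Moser's iteration gives (see \cite[Section 5]{SC92})
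\begin{equation}\label{eq: mean}
P(x)\le\frac C{V(x)}\int_{B(x,1)}P\,\omega^n .
\end{equation}

\noindent{\it Gradient estimate.} The function $u$ is bounded below by Theorem \ref{thm: lower}, and its Riemannian Laplacian is $2n$. Hence $u-\inf u+n(2-t^2)$ is harmonic on $\Omega\times\R$ and positive for $|t|<1$. The gradient estimate of \cite{CY75} shows that $\log(u-\inf u+2n)$ is $C$-Lipschitz. Therefore there is $A_1=A_1(n)$ such that, for each $x\in\Omega$,
\begin{equation}\label{eq: gradient growth}
|\partial u|_\omega^2\le C_x\,e^{A_1d(x,\cdot)}
\end{equation}
with a constant $C_x$ depending on $x$.

\smallskip

We fix $A:=A_0+A_1+2$ once and for all.

\begin{lem}\label{lem: weight}
Let $\mu$ be a positive measure on $\Omega$ such that $\mu(B(y,1))\le aV(y)$ for all $y\in\Omega$. If $A_0+1\le\alpha\le A$, then for all $x\in\Omega$,
$$
\int_\Omega e^{-\alpha d(x,\cdot)}d\mu\le C\,a\,V(x).
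$$
\end{lem}

\begin{proof}
Set $\rho=e^{-\alpha d(x,\cdot)}$. By \eqref{eq: BG} we have $\int\rho\,\omega^n\le CV(x)$, and $\rho(z)/V(z)\le C\rho(y)/V(y)$ when $d(y,z)<1$. Fubini's theorem yields
$$
\int\rho\,d\mu=\int\frac{\rho(z)}{V(z)}\left(\int_{B(z,1)}\omega^n\right)d\mu(z)
\le C\int\frac{\rho(y)}{V(y)}\,\mu(B(y,1))\,\omega^n(y),
$$
and the last term is at most $CaV(x)$.
\end{proof}

\subsection{The upper bound}

Given a smooth psh function $\tilde\psi$, we use from now on the notation
\begin{equation}\label{eq: notation}
f:=\tilde\psi-u,\qquad\sigma:=dd^c\tilde\psi=\omega+dd^cf,\qquad \Pi_k:=\sigma^k\wedge\omega^{n-1-k},
\end{equation}
for $0\le k\le n-1$. The forms $\Pi_k$ are closed and positive. By \eqref{eq: L form}, the inequality $L(\tilde\psi)\le2e^{\tilde\psi}$ implies
\begin{equation}\label{eq: super}
d\tilde\psi\wedge d^c\tilde\psi\wedge\sigma^{n-1}\le e^f\omega^n .
\end{equation}

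\begin{pro}\label{pro: Schwarz}
Let $U\Subset\Omega$ be open, and let $\tilde\psi$ be a smooth psh function near $\bar U$ which satisfies \eqref{eq: super}. Set $m:=\min_{\bar U}f$ and assume that $f>m+1$ on $\partial U$. Then $m\ge-C$.
\end{pro}

\begin{proof}
Set $\e:=A^{-2}$. For $0<t\le\e$, let $h_t:=\max(m+t-f,0)$ in $U$, extended by zero. This is a Lipschitz function with compact support in $U$, and $0\le h_t\le\e$. Set
$$
a(t):=\sup_{y\in\Omega}\frac1{V(y)}\int_{\{h_t>0\}\cap B(y,1)}\omega^n .
$$
The function $a$ is nondecreasing, and $0<a\le1$.

Fix $t$ and $x\in\Omega$, and write $h=h_t$ and $\rho=e^{-Ad(x,\cdot)}$. Almost everywhere we have
\begin{equation}\label{eq: rho}
h^2\rho^{-1}\,d\rho\wedge d^c\rho\le A^2h^2\rho\,\omega\le h\rho\,\omega .
\end{equation}
We consider the integrals
$$
I_k:=\int\rho h\,\sigma^k\wedge\omega^{n-k}\quad(0\le k\le n),\qquad
E_k:=\int\rho\,dh\wedge d^ch\wedge\Pi_k\quad(0\le k<n).
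$$

\smallskip
\noindent{\it Step 1. Comparison of the mixed masses.}
Since $df=-dh$ on $\{h>0\}$, Stokes' theorem gives
$$
I_{k+1}-I_k=\int\rho h\,dd^cf\wedge\Pi_k=E_k+\int h\,d\rho\wedge d^ch\wedge\Pi_k .
$$
By the Cauchy-Schwarz inequality and \eqref{eq: rho}, the last integral is at least $-\sqrt{E_kI_k}$. Hence
\begin{equation}\label{eq: chain}
I_{k+1}\ge\tfrac12(I_k+E_k),\qquad0\le k\le n-1 .
\end{equation}

\smallskip
\noindent{\it Step 2. The energy estimate.}
Set $N:=\int_{\{h>0\}}\rho\,d\tilde\psi\wedge d^c\tilde\psi\wedge\sigma^{n-1}$. We integrate by parts once more, and we use the Cauchy-Schwarz inequality, \eqref{eq: rho} and \eqref{eq: chain}:
$$
I_n=-\int d(\rho h)\wedge d^c\tilde\psi\wedge\sigma^{n-1}
\le\left(\sqrt{E_{n-1}}+\sqrt{I_{n-1}}\right)\sqrt N\le2\sqrt{I_nN}.
$$
Thus $I_n\le4N$, and \eqref{eq: chain} yields $I_0+E_0\le2^{n+2}N$.

On the other hand $f\le m+1$ on $\{h>0\}$, so $N\le Ce^ma(t)V(x)$ by \eqref{eq: super} and Lemma \ref{lem: weight}. Since $h^2\le h$, and $\rho\ge e^{-2A}$ on $B(x,2)$, we obtain
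\begin{equation}\label{eq: Caccioppoli}
\int_{B(x,2)}\bigl(|\partial h_t|_\omega^2+h_t^2\bigr)\omega^n\le Ce^m\,a(t)\,V(x).
\end{equation}

\smallskip
\noindent{\it Step 3. Iteration.}
If $0<s<t\le\e$, then $h_t\ge t-s$ on $\{h_s>0\}$. We combine \eqref{eq: Sobolev} with \eqref{eq: Caccioppoli} and take the supremum over $x$. This gives
$$
(t-s)^2\,a(s)^{1/\kappa}\le Ce^m\,a(t).
$$
For $t_j:=(1+2^{-j})\e/2$ we deduce that $a(t_{j+1})\le\bigl(C'e^m4^j\,a(t_j)\bigr)^\kappa$, where $C'$ depends only on $n$.

Assume that $(C'e^m)^\kappa\le4^{-n}$. Since $(n-1)\kappa=n$, an induction gives $a(t_j)\le4^{-nj}$ for all $j$. Then $a(\e/2)=0$, which is impossible. Therefore $(C'e^m)^\kappa>4^{-n}$.
\end{proof}

\begin{theorem}\label{thm: upper}
One has $u\le\psi+C$ in $\Omega$.
\end{theorem}

\begin{proof}
Let $\psi_j$ be the function associated with $\Omega_j$. Since $u$ is bounded on $\bar\Omega_j$, the function $\psi_j-u$ is an exhaustion of $\Omega_j$. Let $m_j$ be its minimum and set $U:=\{\psi_j-u<m_j+3\}\Subset\Omega_j$.

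Theorem \ref{thm: existence}, applied to $\Omega_j$ with $\eta=1/2$, provides a function $\tilde\psi$ which satisfies the assumptions of Proposition \ref{pro: Schwarz}. Hence $m_j\ge-C$. The theorem follows because $\psi_j\to\psi$.
\end{proof}

This completes the proof of Theorem B. The logarithm disappears when one takes minima, and we get a version of Landau's theorem in which the extinction time replaces the inradius:

\begin{cor}
One has $C^{-1}\le T^{n+1}\min_\Omega e^u\le C$. In particular every holomorphic map $F$ from the unit ball $\B\subset\C^n$ to $\Omega$ satisfies
$$
|J_F(0)|^2\le C\,T^{n+1}.
$$
\end{cor}

\begin{proof}
The first statement follows from Theorem B, as $s^{n+1}(1-\log s)^2$ is bounded on $]0,1]$. The second one then follows from \eqref{eq: Schwarz}.
\end{proof}

\section{Potentials with bounded gradient}\label{sec: gradient}

Condition (1) of Theorem C says that $\psi-u$ is bounded above. We prove the two implications separately.

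\subsection{From the gradient to the volume}

\begin{pro}
If $|\partial u|_\omega^2\le\Gamma$ in $\Omega$, then $\psi-u\le\log\Gamma$.
\end{pro}

\begin{proof}
Fix $\e\in\,]0,1[$. By Theorem \ref{thm: lower}, $(1-\e)\psi-u$ tends to $-\infty$ at $\partial\Omega$, so it attains its maximum $c$ at some point $z$. The function $(u+c)/(1-\e)$ touches $\psi$ from above at $z$. By \eqref{eq: L norm} we get at this point
$$
(1-\e)^{n+1}e^\psi\le L(u)=|\partial u|_\omega^2\,e^u\le\Gamma e^u .
$$
Thus $c\le\log\Gamma-(n+1)\log(1-\e)-\e\psi_0$, and we let $\e\to0$.
\end{proof}

\subsection{From the volume to the gradient}

We keep the notation \eqref{eq: notation}. In this subsection $C_b$ stands for constants depending only on $n$ and $b$. We need the following version of the Chern-Levine-Nirenberg inequalities:

\begin{lem}\label{lem: CLN}
If $\tilde\psi$ is smooth and psh near $\bar B(y,2)$ and $|f|\le b$ there, then
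$$
\int_{B(y,1)}(\omega+df\wedge d^cf)\wedge\Pi_k\le C_b\,V(y),\qquad0\le k\le n-1 .
$$
\end{lem}

\begin{proof}
Set $B_k:=B(y,2-k/n)$. Let $0\le\eta\le1$ be an $n$-Lipschitz function which equals $1$ on $B_{k+1}$ and vanishes outside $B_k$. Integrating $\eta^2dd^c(e^f)\wedge\Pi_k$ by parts, we obtain
$$
\int\eta^2e^f(\sigma+df\wedge d^cf)\wedge\Pi_k=\int\eta^2e^f\omega\wedge\Pi_k-2\int\eta e^fd\eta\wedge d^cf\wedge\Pi_k .
$$
The Cauchy-Schwarz inequality then gives
$$
\int_{B_{k+1}}(\sigma+df\wedge d^cf)\wedge\Pi_k\le C_b\int_{B_k}\omega\wedge\Pi_k .
$$
Since $\sigma\wedge\Pi_k=\omega\wedge\Pi_{k+1}$ for $k\le n-2$, the lemma follows by induction on $k$, starting from \eqref{eq: BG}.
\end{proof}

\begin{theorem}
If $\psi-u\le b$ in $\Omega$, then $|\partial u|_\omega^2\le C_b$ in $\Omega$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm: upper} we can assume, after increasing $b$, that $|\psi-u|\le b-1$. Fix $x\in\Omega$ and $R\ge1$. The ball $B(x,R+5)$ is relatively compact in $\Omega$. Theorem \ref{thm: existence} thus provides a smooth psh function $\tilde\psi$ on this ball which satisfies \eqref{eq: super} and $|f|\le b$.

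Let $r:=d(x,\cdot)$ and $\eta:=\min(1,\max(R+1-r,0))$. Set
$$
\rho:=\eta^2e^{-Ar},\qquad W:=\rho\,e^{-2A^2f},\qquad\Theta:=du\wedge d^cu .
$$
Almost everywhere on $\{\rho>0\}=B(x,R+1)$ we have
\begin{equation}\label{eq: rho 2}
\rho^{-1}d\rho\wedge d^c\rho\le\bigl(2A^2\rho+8e^{-AR}\bigr)\,\omega .
\end{equation}
For $0\le k\le n-1$ we consider
$$
J_k:=\int W\,\Theta\wedge\Pi_k,\qquad F_k:=\int W\,df\wedge d^cf\wedge\Pi_k .
$$

\smallskip
\noindent{\it Step 1. Preliminary bounds.}
By Lemma \ref{lem: CLN}, we can apply Lemma \ref{lem: weight} to the restriction of $(\omega+df\wedge d^cf)\wedge\Pi_k$ to $B(x,R+1)$. With $\alpha=A$ and $\alpha=A_0+1$ we get respectively
$$
F_k\le C_bV(x),\qquad\int_{B(x,R+1)}\omega\wedge\Pi_k\le C_b\,e^{(A_0+1)R}\,V(x).
$$
Since $\Theta\le|\partial u|^2_\omega\,\omega$, the second bound and \eqref{eq: gradient growth} imply that
\begin{equation}\label{eq: tail}
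e^{-AR}\int_{B(x,R+1)}\Theta\wedge\Pi_k=O(e^{-R}),
\end{equation}
where the implied constant depends on $x$ and $b$ but not on $R$. Moreover $du=d\tilde\psi-df$, so \eqref{eq: super} gives
$$
J_{n-1}\le2\int We^f\omega^n+2F_{n-1}\le C_bV(x).
$$

\smallskip
\noindent{\it Step 2. Descending from $J_{n-1}$ to $J_0$.}
Fix $k\le n-2$ and set $S:=\sigma^k\wedge\omega^{n-2-k}$, so that $\omega\wedge S=\Pi_k$. Since $d\Theta=-du\wedge\omega$, Stokes' theorem yields
\begin{align*}
J_{k+1}-J_k&=\int W\,dd^cf\wedge\Theta\wedge S\\
&=-\int dW\wedge d^cf\wedge\Theta\wedge S+\int W\,du\wedge d^cf\wedge\Pi_k .
\end{align*}
The last integral is at least $-\frac14J_k-F_k$.

To estimate the first one, we write $-dW=2A^2W\,df-e^{-2A^2f}d\rho$ and complete the square, using that $\Theta\wedge S$ is positive. By \eqref{eq: rho 2} and \eqref{eq: tail},
\begin{align*}
-\int dW\wedge d^cf\wedge\Theta\wedge S&\ge-\frac1{8A^2}\int_{\{\rho>0\}} e^{-2A^2f}\rho^{-1}d\rho\wedge d^c\rho\wedge\Theta\wedge S\\
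&\ge-\tfrac14J_k-O(e^{-R}).
\end{align*}
Therefore $J_k\le2J_{k+1}+2F_k+O(e^{-R})$. Together with Step 1 this gives $J_0\le C_bV(x)+O(e^{-R})$.

\smallskip
\noindent{\it Step 3. The pointwise bound.}
The weight $W$ is at least $1/C_b$ on $B(x,1)$. Letting $R\to+\infty$, we obtain
$$
\int_{B(x,1)}|\partial u|_\omega^2\,\omega^n\le C_bV(x).
$$
By \eqref{eq: Bochner}, $P:=|\partial u|^2_\omega$ satisfies $\Delta_\omega P\ge n-P$. Hence $P(x)\le C_b$ by \eqref{eq: mean}.
\end{proof}

\section{A domain with real analytic boundary}\label{sec: example}

We finally prove Theorem D. Here $n=3$ and
$$
\Omega=\{|z_1|^2+|z_2|^4|z_3|^2+|z_2|^8+|z_3|^8<1\}.
$$
The defining polynomial is psh and has a positive radial derivative on $\partial\Omega$, so $\Omega$ is pseudoconvex with real analytic boundary. On $\{z_2\ne0\}$ we use the coordinates
$$
\zeta:=(z_1,z_2,z_2^2z_3),
$$
whose Jacobian is $z_2^2$.

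\subsection{An explicit barrier}

\begin{lem}\label{lem: barrier example}
One has
$$
e^\psi\ge\frac{9\,|z_2|^2}{\bigl(1-|z_1|^2-|z_2|^4|z_3|^2\bigr)^3}\quad\text{in }\Omega .
$$
\end{lem}

\begin{proof}
Let $e^\theta$ denote the right-hand side. Then $\theta=U(\zeta_1,\zeta_3)+\log|\zeta_2|^2$, where $U$ is the K\"ahler-Einstein potential of the unit ball of $\C^2$.

In the coordinates $\zeta$ the Hessian of $\theta$ is $HU\oplus0$, so $L^+(\theta)=e^U|\zeta_2|^{-2}$. By \eqref{eq: covariance}, in the coordinates $z$ we have $L^+(\theta)=e^U|z_2|^2=e^\theta$. Hence $w:=-4e^{-\theta/4}$ satisfies $L^+(w)=1$ on $\Omega\cap\{z_2\ne0\}$. It is negative, and it tends to $-\infty$ along $\Omega\cap\{z_2=0\}$.

Fix $\lambda>1$. If $\lambda w+v$ were positive somewhere, it would attain its maximum at a point of $\Omega\cap\{z_2\ne0\}$. Up to a constant, $\lambda w$ would touch $-v$ from below at this point, which contradicts $L^+(\lambda w)>1$. Letting $\lambda\to1$ we get $w\le-v$, i.e.\ $\theta\le\psi$.
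\end{proof}

\subsection{The volume form along a family of annuli}

Fix a small $t>0$, and set $a:=\sqrt{1-t}$ and $\ell:=\log(1/t)$. Let $I$ be the middle third of the interval $]-\ell/6,-\ell/7[$. From now on $c$ and $C$ denote positive constants independent of $t$.

\begin{pro}\label{pro: annuli}
At the points $z=(a,z_2,0)$ with $\log|z_2|\in I$,
$$
c\,\frac{|z_2|^2}{t^3\ell^2}\le e^u\le C\,\frac{|z_2|^2}{t^3\ell^2}
\qquad\text{and}\qquad
e^u\le\frac{C}{v^4\,\bigl(1+\log(T/v)\bigr)^2}.
$$
\end{pro}

\begin{proof}
Consider the product
$$
D:=\{|\zeta_1-a|<t/8\}\times\{t^{1/6}<|\zeta_2|<t^{1/7}\}\times\{|\zeta_3|^2<t/4\}.
$$
The map $\zeta\mapsto(\zeta_1,\zeta_2,\zeta_3/\zeta_2^2)$ sends $D$ into $\Omega$ for small $t$. Indeed, on $D$,
$$
|\zeta_1|^2+|\zeta_3|^2+|\zeta_2|^8+\frac{|\zeta_3|^8}{|\zeta_2|^{16}}\le1-t+\frac t3+\frac t4+t^{8/7}+t^{4/3}<1 .
$$
The K\"ahler-Einstein density of $D$ is the product of the Poincar\'e densities of its factors. At $(a,\zeta_2,0)$ with $\log|\zeta_2|\in I$, it is at most $C\,t^{-2}\cdot|\zeta_2|^{-2}\ell^{-2}\cdot t^{-1}$. The upper bound $e^u\le C|z_2|^2t^{-3}\ell^{-2}$ thus follows from \eqref{eq: Schwarz}.

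At the points under consideration the defining polynomial is at most $1-t/2$, hence $\delta\ge ct$. By \eqref{eq: barriers} this gives $1+\log(T/v)\le C\ell$. Moreover Lemma \ref{lem: barrier example} gives $(4/v)^4=e^\psi\ge9|z_2|^2t^{-3}$.

These two estimates and Theorem \ref{thm: lower} yield the lower bound on $e^u$. Combined with the upper bound just proved, they also yield the last inequality.
\end{proof}

\subsection{Proof of Theorem D}

Assertion (1) is contained in Proposition \ref{pro: annuli}.

By uniqueness, $u$ is invariant under rotations of $z_2$. The function
$$
g(s):=u(a,e^s,0)-2s
$$
is convex, and its oscillation on $I$ is at most $C$ by Proposition \ref{pro: annuli}. Since $I$ has length $\ell/126$, we have $|g'|\le C/\ell$ on the middle third of $I$. There is therefore a point $s_0\in I$ with
$$
|g'(s_0)|\le C/\ell\qquad\text{and}\qquad g''(s_0)\le C/\ell^2 .
$$
Consider the disc $\Sigma_t:=\{(a,z_2,0)\ ;\ |z_2|\le e^{s_0}\}\subset\Omega$. Its area and the length of its boundary satisfy
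$$
\int_{\Sigma_t}\omega=\pi\bigl(2+g'(s_0)\bigr)\longrightarrow2\pi,\qquad
{\rm length}_\omega(\partial\Sigma_t)=\pi\sqrt{2g''(s_0)}\longrightarrow0
$$
as $t\to0$. By Stokes' theorem, $\omega$ cannot be the differential of a $1$-form which is bounded with respect to $\omega$. This proves (2).

The disc $\{(a,z_2,0)\ ;\ |z_2|<t^{1/8}\}$ is contained in $\Omega$, while $|z_2|\le t^{1/7}$ on $\Sigma_t$. Hence the Kobayashi-Royden length of $\partial/\partial z_2$ is at most $2t^{-1/8}$ on $\Sigma_t$ for small $t$. If $\omega$ were dominated by a multiple of the Kobayashi-Royden metric, we would get
$$
\int_{\Sigma_t}\omega\le C\,t^{2/7-1/4}\longrightarrow0,
$$
a contradiction. This proves (3). \qed

\end{document}
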